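\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand\Spec{\operatorname{Spec}}
\newcommand\Frac{\operatorname{Frac}}
\newcommand\Gal{\operatorname{Gal}}
\newcommand\GL{\operatorname{GL}}
\newcommand\Br{\operatorname{Br}}
\newcommand\cd{\operatorname{cd}}
\newcommand\mo{\mathcal{O}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title[Serre's Conjecture II for analytic surfaces]{Serre's Conjecture II for affinoid surfaces and two-dimensional local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Serre's Conjecture II for the field of meromorphic functions on an affinoid surface over an algebraically closed non-archimedean field of characteristic zero. We also prove it for two-dimensional excellent henselian local domains of mixed characteristic with algebraically closed residue field, and for algebraic and affinoid curves over the completed maximal unramified extension of $\mathbb{Q}_p$. All types of groups and all residue characteristics are allowed. One ingredient is that every torsor over the fraction field of an affinoid surface is induced from the function field of an algebraic surface.
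\end{abstract}
\maketitle

\section{Introduction}

By a theorem of Steinberg, torsors under connected linear algebraic groups over a perfect field of cohomological dimension at most one are trivial. Serre's Conjecture II \cite[III.3.1]{Ser} predicts that a perfect field $F$ with $\cd F\le 2$ has the following property:
\begin{enumerate}
\item[(S)] $H^1(F,G)=1$ for every semisimple simply connected $F$-group $G$.
\end{enumerate}
The vanishing is known for classical groups and for types $G_2$ and $F_4$, by Merkurjev--Suslin and Bayer-Fluckiger--Parimala \cite{BP}. Gille \cite{Gi1} and Chernousov \cite{Che} proved it for groups of trialitarian type $D_4$ and of types $E_6$, $E_7$ whose Tits algebras have small index. The general case is open (see the accounts \cite{Gi2,Gi3}).

The full property (S) is known for several kinds of two-dimensional fields from geometry. Colliot-Th\'el\`ene, Gille and Parimala \cite{CGP} proved it for fraction fields of two-dimensional excellent henselian local domains whose residue field is algebraically closed {\em of characteristic zero}. The proof for function fields of algebraic surfaces over algebraically closed fields was completed by de Jong, He and Starr \cite[Theorem 1.5]{dJHS}. Benoist \cite{Ben} proved it for fields of meromorphic functions on complex Stein surfaces.

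Here we treat rigid analytic surfaces, and we remove the hypothesis on the residue characteristic from the theorem of \cite{CGP}. We do not prove the conjecture for arbitrary fields. The fields $F$ below have characteristic zero, so they are perfect, as in Serre's original formulation; the variant for imperfect fields is not considered. A non-archimedean field is complete for a non-trivial absolute value.

\begin{theorem}\label{surf}
Let $K$ be an algebraically closed non-archimedean field of characteristic zero, and $A$ a $K$-affinoid domain of dimension two (possibly singular). Then $\Frac A$ satisfies (S).
\end{theorem}

An example is the fraction field of $\mathbb{C}_p\langle x,y\rangle$. Theorem \ref{surf} follows from \cite{dJHS} and the next result, in which $K$ need not be algebraically closed.

\begin{theorem}\label{desc}
Let $K$ be a non-archimedean field of characteristic zero, $A$ a $K$-affinoid domain of dimension $n\in\{1,2\}$, and $H$ a linear algebraic $K$-group with reductive identity component. Every $H$-torsor over $\Frac A$ descends to a subfield which is finitely generated of transcendence degree $n$ over $K$.
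\end{theorem}

The proof reduces the structure group to a finite group, and makes the branch curve of the resulting cover algebraic by an analytic change of coordinates. It then uses the rigidity of covers with a fixed branch curve. The closest earlier results are Elkik's algebraization of smooth affinoids \cite{Elk}, and the algebraization ``in one direction'' of singular affinoids by Gabber and Zavyalov \cite{GZ}.

\begin{theorem}\label{curves}
Let $K$ be a henselian discretely valued field of characteristic zero with algebraically closed residue field. Then (S) holds for
\begin{enumerate}
\item[(a)] the function field of any curve over $K$;
\item[(b)] the fraction field of any one-dimensional $K$-affinoid domain, if $K$ is complete.
\end{enumerate}
\end{theorem}

The fields in (a) are $C_2$, so only type $E_8$ needs an argument there. We extend the torsor to a regular model, whose special fiber is in general reducible and non-reduced. We then apply the theorem of Drinfeld and Simpson \cite{DS} on Borel reductions, in the form proved for arbitrary singular curves by Belkale and Fakhruddin \cite{BF}.

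\begin{theorem}\label{local}
Let $B$ be a two-dimensional excellent henselian local domain with algebraically closed residue field, of any characteristic. If $\Frac B$ has characteristic zero, then it satisfies (S).
\end{theorem}

An example is $B=W(\overline{\mathbb{F}}_p)[[y]]$. The proof of Theorem \ref{desc} does not apply to this ring, because covers can be wildly ramified along $p=0$. Instead we cut the open unit disc into a closed disc and an annulus at the boundary, trivialize on each piece, and glue. The gluing is an instance of the field patching of Harbater, Hartmann and Krashen \cite{HHK}, carried out on a circle of irrational radius as in the work of Mehmeti \cite{Meh}.

Two consequences are given in Section \ref{app}.

\section{Proof of Theorems 1.1 and 1.2}

In this section $K$ is any non-archimedean field of characteristic zero and $n\in\{1,2\}$. Let $T=K\langle x_1,\dots,x_n\rangle$ with the Gauss norm, and let $P=K[x_1,\dots,x_n]$. Recall that $T$ is factorial and that its ideals are closed. If $Z$ is an affine $P$-scheme of finite type, a closed embedding in $\mathbb{A}^N_P$ gives $Z(T)\subset T^N$ a topology, which is independent of the embedding.

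The first lemma is a form of Tougeron's finite determinacy argument \cite{Tou}.

\begin{lemma}\label{poly}
Let $\Delta\in T$ be non-zero and squarefree. There is a $K$-automorphism $\sigma$ of $T$ such that $\sigma(\Delta)$ is a unit times an element of $P$.
\end{lemma}
\begin{proof}
For $n=1$ this is Weierstrass preparation. Let $n=2$, and scale $\Delta$ so that $\|\Delta\|\le 1$. Put $g_0=\Delta$, $g_i=\partial\Delta/\partial x_i$ for $i=1,2$, and $J=(g_0,g_1,g_2)$. The ideal $J$ defines the singular locus of the reduced curve $\Delta=0$, so $T/J^2$ is finite dimensional over $K$.

Fix $0<\epsilon<1$. For a matrix $u=(u_{ij})_{0\le i,j\le 2}$ over $T$ with $\|u\|\le\epsilon$, put $v_i=\sum_j u_{ij}g_j$. Taylor expansion gives series $h_{ab}\in T\langle V_0,V_1,V_2\rangle$ of norm at most one, independent of $u$, such that
\begin{align}\label{taylor}
(1+v_0)\Delta(x_1+v_1,x_2+v_2)&=\Delta+\sum_i v_ig_i+\sum_{a,b}v_av_bh_{ab}(v)\\
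&=\Delta+\sum_{i,j}g_ig_j\bigl(u_{ij}+q_{ij}(u)\bigr),\notag
\end{align}
where $q_{ij}(u)=\sum_{a,b}u_{ai}u_{bj}h_{ab}(v)$. On the ball $\|u\|\le\epsilon$ the map $q$ is $\epsilon$-Lipschitz, and $q(0)=0$. Hence $u+q(u)=e$ has a solution in this ball whenever $\|e\|\le\epsilon$. By the open mapping theorem, the sums $\sum g_ig_je_{ij}$ with $\|e\|\le\epsilon$ form a neighborhood of $0$ in $J^2$. So every element of $\Delta+J^2$ sufficiently close to $\Delta$ has the form \eqref{taylor}.

There are polynomials among these elements. Indeed, $P$ is dense in $T$, so it contains a finite dimensional complement $V$ of $J^2$. The projection $\lambda:T\to V$ along $J^2$ is continuous. If $f_m\in P$ tend to $\Delta$, then the polynomials $f_m+\lambda(\Delta-f_m)$ lie in $\Delta+J^2$ and tend to $\Delta$.

Finally, since $\|v\|<1$, the substitution $x_i\mapsto x_i+v_i$ is an automorphism of $T$, and $1+v_0$ is a unit.
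\end{proof}

The next lemma is standard (cf. \cite{Elk}).

\begin{lemma}\label{open}
\begin{enumerate}
\item[(a)] If $W\to Z$ is an \'etale morphism of affine $P$-schemes of finite type, then $W(T)\to Z(T)$ is open.
\item[(b)] If $S$ is a smooth affine $P$-scheme, the points of $S(T)$ whose coordinates are algebraic over $\Frac P$ are dense.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), write $W\subset Z\times\mathbb{A}^m$ as the zero scheme of $m$ equations whose Jacobian determinant is a unit on $W$ \cite[Tag 00U9]{St}. Then apply Newton's method in the Banach algebra $T$.

For (b), embed $S$ in $\mathbb{A}^N_P$. By smoothness there is an affine \'etale neighborhood $W\to\mathbb{A}^N_P$ of $S$ with a retraction $r:W\to S$ over $P$ \cite[Tag 07M7]{St}. Let $U\subset S(T)$ be open and non-empty. Then $r^{-1}(U)$ is open and non-empty. By (a) it contains a point $w$ whose image in $T^N$ lies in $P^N$. The fiber of $W$ over this $P$-point is \'etale over $P$. Therefore the coordinates of $w$, and hence those of $r(w)\in U$, are algebraic over $\Frac P$.
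\end{proof}

Given $0\ne\Delta\in P$ and a $P$-scheme $Z$, write $Z^\circ$ for the open subscheme where $\Delta$ is invertible.

\begin{lemma}\label{rigid}
Let $S$ be a smooth affine $P$-scheme, $\Gamma$ a finite group, and $Y\to S^\circ$ a $\Gamma$-torsor. There is an \'etale morphism $W\to S\times_PS$, with $W$ affine, such that the diagonal lifts to $S\to W$ and the two pull backs of $Y$ to $W^\circ$ are isomorphic.
\end{lemma}
\begin{proof}
Let $Z=S\times_PS$, with projections $p_1,p_2$ and diagonal $\delta$. We write $j$ for each inclusion of the form $Z^\circ\subset Z$. Let $I$ be the \'etale sheaf on $Z^\circ$ of isomorphisms of torsors $p_1^*Y\to p_2^*Y$. We claim that the base change map
\begin{equation}\label{bc}
\delta^*j_*I\longrightarrow j_*\delta^*I
\end{equation}
is an isomorphism. This may be checked \'etale locally on $S$.

We use the smooth base change theorem \cite[XVI, 1.1 and 1.2]{SGA4}: in characteristic zero, $j_*$ of a sheaf of sets and $R^1j_*$ of a finite group commute with smooth base change. By the statement for $R^1j_*\Gamma$, we may assume that $S\to\Spec P$ factors through an \'etale $P$-scheme $V$, and that $Y$ is the pull back of a torsor $Y_0$ on $V^\circ$. On the open neighborhood $S\times_VS$ of the diagonal, $I$ is then the pull back of the sheaf $I_0$ of automorphisms of $Y_0$. Both $S\times_VS$ and $S$ are smooth over $V$. So both sides of \eqref{bc} are identified with the pull back of $j_*I_0$ to $S$, which proves the claim.

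The identity of $Y$ thus gives a global section of $\delta^*j_*I$. By \cite[Tag 09ZH]{St} it extends to a section of $j_*I$ over the henselization of $Z$ along the diagonal, and hence over an affine \'etale neighborhood $W$ of the diagonal. This is a section of $I$ over $W^\circ$.
\end{proof}

\begin{proposition}\label{galois}
Let $\Omega/\Frac T$ be a finite Galois extension with group $\Gamma$. Then $\Omega$ contains a $\Gamma$-stable subfield $\Omega_0$, finitely generated of transcendence degree $n$ over $K$, on which $\Gamma$ acts faithfully.
\end{proposition}
\begin{proof}
The extension is the generic fiber of a $\Gamma$-torsor over $T[1/\Delta]$ for some squarefree $\Delta\neq 0$. The assertion is unchanged if we twist by a $K$-automorphism of $T$. By Lemma \ref{poly} we may therefore assume that $\Delta\in P$.

The homomorphism $P\to T$ is regular. Indeed, $P$ is excellent, and the map induces an isomorphism of completed local rings at each maximal ideal of $T$. By Popescu's theorem \cite[Tag 07GC]{St}, $T$ is a filtered colimit of smooth $P$-algebras. Our torsor is therefore of the form $a^*Y$, where $S$ is a smooth affine $P$-scheme, $Y$ is a $\Gamma$-torsor on $S^\circ$, and $a\in S(T)$.

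Take $W$ as in Lemma \ref{rigid}. The point $(a,a)$ lifts to $W(T)$. By Lemma \ref{open} there is $a'\in S(T)$, with coordinates algebraic over $\Frac P$, such that $(a,a')$ also lifts to $W(T)$. Then $a^*Y\cong a'^*Y$. Let $L\subset\Frac T$ be the field generated by $P$ and the coordinates of $a'$. The generic fiber of $a'^*Y$ comes from a $\Gamma$-torsor $\Spec\Omega_0$ over $L$. Thus $\Omega\cong\Omega_0\otimes_L\Frac T$, and $\Omega_0$ is as required.
\end{proof}

The following is a weak form of a theorem of Chernousov, Gille and Reichstein \cite{CGR}. We include the argument because $H$ may be disconnected.

\begin{lemma}\label{finite}
Let $H$ be as in Theorem \ref{desc}, and $E$ an $H$-torsor over a field $F\supset K$. The structure group of $E$ reduces to a finite $K$-subgroup of $H$.
\end{lemma}
\begin{proof}
Let $\Theta\subset H$ be a maximal $K$-torus and $N$ its normalizer. The quotient $E/N$ is the variety of maximal tori of the twist of $H$ by $E$, so it has an $F$-point. We may therefore assume that $H=N$.

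Since $N/\Theta$ is finite, there is a finite $K$-subgroup $\Phi$ with $N=\Phi\Theta$ \cite[Theorem 1.1]{Bri}. Let $m$ be a multiple of the order of $\Phi$, and put $\Phi_m=\Phi\cdot\Theta[m]$. Then $E/\Phi_m$ is a torsor under the twist of $\Theta/\Theta[m]$ by $E$. Its class has some finite order $m'$. The torsor $E/\Phi_{mm'}$ is its push out along the twist of $\Theta/\Theta[m]\to\Theta/\Theta[mm']$. After identifying both tori with $\Theta$, this map is multiplication by $m'$. Hence $E/\Phi_{mm'}$ has an $F$-point.
\end{proof}

\subsection{Proof of Theorem 1.2}
By Noether normalization, $F=\Frac A$ is a finite extension of $\Frac T$. By Lemma \ref{finite} we may assume that $H$ is finite. Let $K'/K$ be a finite Galois extension over which $H$ is constant. Choose a finite Galois extension $\Omega/\Frac T$ which contains $F$ and $K'$ and splits the torsor.

Take $\Omega_0$ as in Proposition \ref{galois}, and replace it by $\Omega_0K'$. The torsor is given by a cocycle of $\Gamma'=\Gal(\Omega/F)$ with values in $H(\Omega)=H(\Omega_0)$. Since $\Gamma'$ acts faithfully on $\Omega_0$, the same cocycle defines a torsor over $\Omega_0^{\Gamma'}\subset F$, which induces the given one. \qed

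\subsection{Proof of Theorem 1.1}\label{pairs}
Let $G$ be semisimple and simply connected over $F=\Frac A$, and let $E$ be a $G$-torsor. Let $G_s$ be the split form of $G$ over $K$. The automorphism group of the pair consisting of $G_s$ and its trivial torsor is $H=G_s\rtimes\operatorname{Aut}(G_s)$, whose identity component is semisimple. The pair $(G,E)$ therefore corresponds to an $H$-torsor over $F$. By Theorem \ref{desc} it descends to the function field of an algebraic surface over $K$. This field satisfies (S) by \cite[Theorem 1.5]{dJHS}, so $E$ is trivial. \qed

\section{Proof of Theorem 1.3}

From now on $E_8$ denotes the split group of that type. We use the following known results, in which $F$ has characteristic zero.
\begin{enumerate}
\item[(A)] Suppose that $\cd F\le2$, and that index equals period for Brauer classes of $2$-power or $3$-power order over all finite extensions of $F$. Then $H^1(F,G)=1$ for all semisimple simply connected $G$ without factors of type $E_8$ \cite[Theorem 1.2]{CGP}.
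\item[(B)] A $C_2$-field satisfies the hypotheses of (A) (see \cite[II.4.5]{Ser} and \cite{Art}).
\item[(C)] If $\cd F\le2$, an $E_8$-torsor over $F$ which is split by a cyclic extension of degree $2$, $3$ or $5$ is trivial (\cite{Gi1}; see also \cite{Gi2}).
\item[(D)] Every $E_8$-torsor over $F$ is split by a finite extension whose degree has no prime factor other than $2$, $3$ and $5$ \cite{Tit}.
\end{enumerate}

A simply connected semisimple group is a product of Weil restrictions of absolutely almost simple groups, and $\operatorname{Aut}(E_8)=E_8$. Hence a field satisfies (S) as soon as it satisfies the hypotheses of (A) and $H^1(F',E_8)=1$ for all its finite extensions $F'$.

\subsection{Complete discretely valued fields}
For perfect residue fields the next result is due to Bruhat and Tits \cite{BT}. We need it for imperfect residue fields, and we combine their method with (C). The facts used about parahoric subgroups of split groups can be found in \cite{KP}.

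\begin{proposition}\label{dvf}
Let $L$ be a complete discretely valued field of characteristic zero whose residue field $\kappa$ is $C_1$. Then $H^1(L,E_8)=1$.
\end{proposition}
\begin{proof}
Write $G=E_8$, let $\Theta$ be a split maximal torus, and let $E$ be a $G$-torsor over $L$. Let $p=\operatorname{char}\kappa$. Finite extensions of $\kappa$ have trivial Brauer group, and $[\kappa:\kappa^p]\le p$ if $p>0$. Hence $\cd L\le2$; at the prime $p$ this is Kato's theorem \cite{Ka2}.

{\em Step 1: $E$ is split by a tamely ramified extension.} This is clear if $p=0$. Otherwise the maximal tame extension $L^t$ has pro-$p$ absolute Galois group. If $p>5$, then $E$ is trivial over $L^t$ by (D). If $p\le5$, then $E$ is split by a finite tower of cyclic extensions of degree $p$ of $L^t$. All fields in the tower have cohomological dimension at most two, so we can descend it using (C).

{\em Step 2: $E$ is split by an unramified extension.} Let $L'/L$ be a finite tame Galois extension which splits $E$, with residue field $\kappa'$. Let $L_0$ be its maximal unramified subextension. The group $\Gamma=\Gal(L'/L_0)$ is cyclic of order $e$ invertible in $\kappa$, and it acts trivially on $\kappa'$. Represent $E_{L_0}$ by a cocycle $z:\Gamma\to G(L')$.

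The natural action of $\Gamma$ on the building of $G$ over $L'$ fixes the apartment of $\Theta$ pointwise. The twisted action $\gamma*x=z_\gamma\gamma(x)$ has a fixed point, since $\Gamma$ is finite. Replacing $z$ by a cohomologous cocycle, we may take this point $x$ in the closed fundamental alcove. Since $G$ is simply connected, $z$ then has values in the parahoric subgroup attached to $x$.

Let $M$ be the reductive quotient of this parahoric, a split group over $\kappa'$. The alcoves whose closure contains $x$ correspond to the Borel $\kappa'$-subgroups of $M$. The twisted action on these alcoves comes from an action of $\Gamma$ on $M$ by $\kappa'$-automorphisms. The fixed scheme of $\Gamma$ in the flag variety of $M$ is smooth, because $e$ is invertible. It is non-empty, because $\Gamma$ is cyclic and an automorphism of a reductive group over an algebraically closed field stabilizes a Borel subgroup. It therefore has a point over a finite separable extension of $\kappa'$. Enlarge $L_0$ and $L'$ by the corresponding unramified extension. The twisted action now stabilizes an alcove, so we may assume that $z$ has values in the standard Iwahori subgroup $I$.

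Let $I^+$ be the kernel of $I\to\Theta(\kappa')$. The image of $z$ in $\Theta(\kappa')$ is a homomorphism $\Gamma\to\Theta(\kappa')[e]$. By Hensel's lemma it lifts to a homomorphism $t:\Gamma\to\Theta(L_0)[e]$, which is a cocycle with values in $I$. The group $I^+$ is complete for its Moy--Prasad filtration. This filtration is stable under $\Gamma$ and $I$, and its graded pieces are $\kappa'$-vector spaces. Since $e$ is invertible on these, successive approximation gives $H^1(\Gamma,{}_tI^+)=1$. Thus $z$ is cohomologous to $t$, whose class in $H^1(\Gamma,\Theta(L'))$ is trivial by Hilbert's Theorem 90.

{\em Step 3: $E$ is trivial.} Let $L'/L$ now be an unramified Galois extension which splits $E$. By the same fixed point argument, $E$ is given by a cocycle with values in a standard parahoric subgroup. So $E$ is the generic fiber of a torsor under a standard parahoric group scheme $\mathcal{P}$ over the valuation ring of $L$. This group scheme is smooth, and its special fiber is an extension of a connected reductive group by a split unipotent group. Since $\kappa$ is $C_1$, we have $H^1(\kappa,\mathcal{P}_\kappa)=1$ by Steinberg's theorem in the form \cite[8.6]{BS}. The torsor is then trivial by Hensel's lemma.
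\end{proof}

\subsection{Algebraic and affinoid curves}
Let $K$ be as in Theorem \ref{curves}, with valuation ring $\mo$ and residue field $k$, and let $F$ be the function field of a curve over $K$. By Lang's theorems \cite{Lan}, $K$ is $C_1$ and $F$ is $C_2$. Finite extensions of $F$ are fields of the same kind. By (A) and (B), part (a) will follow once we show that every $E_8$-torsor $E$ over $F$ is trivial.

The ring $\mo$ is excellent, so $F$ is the function field of a regular surface $X$ which is flat and projective over $\mo$. The torsor $E$ extends over a dense open subset of $X$. Let $\xi$ be one of the finitely many points of codimension one outside this open set. Its residue field is a finite extension of $K$ or the function field of a curve over $k$, and so is $C_1$. By Proposition \ref{dvf}, $E$ is trivial over the completion of $F$ at $\xi$. Gluing $E$ to the trivial torsor over $\widehat{\mo}_{X,\xi}$ extends it over $\mo_{X,\xi}$.

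In this way $E$ extends to the complement of finitely many closed points of $X$. On a regular surface, a torsor under a reductive group extends across finitely many closed points \cite[Th\'eor\`eme 6.13]{CS}. Hence $E$ extends to $X$.

We now apply \cite[Theorem 1.3]{BF}: if $X\to S$ is a proper, flat and finitely presented curve, every principal bundle on $X$ under a split connected reductive group admits a Borel reduction after a surjective \'etale base change $S'\to S$. Here $S=\Spec\mo$ is strictly henselian, so $S'\to S$ has a section. Therefore $E$ reduces to a split Borel subgroup, and is trivial over $F$. This proves (a).

Part (b) follows from (a) and Theorem \ref{desc} with $n=1$, by the argument of Section \ref{pairs}. \qed

\medskip
In the next section we will also need the following.

\begin{lemma}\label{index}
Let $L$ be a field as in Theorem \ref{curves}(b) or as in Proposition \ref{dvf}. Let $m$ be a power of $2$ or of $3$, and $D$ a central simple $L$-algebra whose period divides $m$. Then the index of $D$ divides $m$.
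\end{lemma}
\begin{proof}
The algebras of degree $d$ and period dividing $m$ are exactly those which come from torsors under $\GL_d/\mu_m$. In the first case, Theorem \ref{desc} therefore descends $D$ to an algebra of period dividing $m$ over the function field of a curve over $K$, and (B) applies.

In the second case, finite extensions of $L$ are of the same kind. By induction on $m$ we may assume that $D$ has prime period $\ell$. Suppose that $D$ is split by an unramified extension. Since $\Br\kappa=0$, its class is that of a cyclic algebra $(\chi,\varpi)$, with $\chi$ an unramified character of order $\ell$ and $\varpi$ a uniformizer. So its index is $\ell$. Otherwise $\ell=\operatorname{char}\kappa$ and $[\kappa:\kappa^\ell]=\ell$. Under these conditions a class of period $\ell$ which is not split by an unramified extension has index $\ell$, by \cite[\S4, Lemma 5]{Ka1}.
\end{proof}

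\section{Proof of Theorem 1.4}

We first reduce to the complete case. The normalization of $B$ is finite over $B$ and local, so we may assume that $B$ is normal. Its completion $\widehat{B}$ is then a normal domain. A point of a torsor over $\Frac\widehat{B}$ gives, after clearing denominators, a solution in $\widehat{B}$ of polynomial equations over $B$ in which one unknown, the denominator, is non-zero. By Artin approximation \cite[Tag 07QY]{St} there is such a solution in $B$.

So assume that $B$ is complete and normal, with residue field $k$ and fraction field $F$. By Cohen's structure theorem, $B$ is finite over $R=\mo[[y]]$. Here $\mo=W(k)$ if $k$ has positive characteristic, and $\mo=k[[\pi]]$ otherwise. Since $B$ is Cohen--Macaulay, it is a free $R$-module. Let $\pi$ be a uniformizer of $\mo$, and put $K=\Frac\mo$ and $Q=\Frac R$.

\subsection{Cutting the disc}
Let $0<\rho<1$ be a real number no positive power of which lies in $|K^\times|$. Let $R_0$ be the ring of series
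$$f=\sum_{i\in\mathbb{Z}}a_iy^i,\qquad a_i\in K,\quad |a_i|\rho^i\to0\ \text{ as } i\to\pm\infty,$$
with the norm $|f|=\max|a_i|\rho^i$. For $f\ne0$ the maximum is attained at exactly one index, so $R_0$ is a complete valued field. Consider the two subrings
$$R_1=\{f\in R_0\mid a_i=0\text{ for }i<0\},\qquad R_2=\{f\in R_0\mid \sup|a_i|<\infty\}.$$
They are Banach $K$-algebras, for the norms $|f|$ and $\max(|f|,\sup|a_i|)$ respectively, and $R_1\cap R_2=R[1/\pi]$.

For $f\in R_0$, let $f^+\in R_1$ be the sum of the terms with $i\ge0$, and $f^-\in R_2$ the sum of the others. The norms of $f^+$ in $R_1$ and of $f^-$ in $R_2$ are at most $|f|$. Put $Q_i=\Frac R_i\subset R_0$.

\begin{lemma}\label{inter}
$Q_1\cap Q_2=Q$.
\end{lemma}
\begin{proof}
Write a non-zero $f\in R_0$ as $ay^r(1+c)$ with $a\in K^\times$ and $|c|<1$. The contraction $w\mapsto c-w^+w^-$ of the ball $|w|\le|c|$ has a fixed point $w$. Then
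$$f=(1+w^+)\cdot ay^r(1+w^-),$$
where the first factor is a unit of $R_1$ and the second is a unit of $R_2$. If $f\in R_1$, the second factor lies in $R_1\cap R_2$. If $f\in R_2$, the first one does.

So for $i=1,2$, every non-zero element of $R_i$ is a unit times an element of $R[1/\pi]$. Given $g\in Q_1\cap Q_2$, we can therefore find a non-zero $h\in R[1/\pi]$ with $hg\in R_1\cap R_2=R[1/\pi]$.
\end{proof}

For $i=0,1,2$, put $B_i=B\otimes_RR_i$ and $F_i=B\otimes_RQ_i$. Each $F_i$ is a finite product of fields, and $F_0=B_0$. By Lemma \ref{inter},
\begin{equation}\label{meet}
F_1\cap F_2=F\quad\text{inside } F_0.
\end{equation}
Fix an $R$-basis of $B$. The maximum of the norms of the coordinates makes each $B_i$ a Banach algebra. We define $w^+\in B_1$ and $w^-\in B_2$ for $w\in B_0$ coordinate by coordinate. Since $K[y,y^{-1}]$ is dense in $R_0$, the field $F$ is dense in $F_0$.

\begin{lemma}\label{factor}
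Let $G$ be $\GL_N$ or $E_8$. Then $G(F_0)=G(F_1)G(F_2)$.
\end{lemma}
\begin{proof}
Regard $G$ as a smooth group scheme over $\mo$, of relative dimension $d$. Its formal group law has the form $u+v+q(u,v)$, where $q\in\mo[[u,v]]^d$ has order at least two. Every $u\in B_i^d$ of norm less than one defines a point $\phi(u)\in G(B_i)$. For $i=0$ these points contain a neighborhood of the identity.

Let $c\in B_0^d$ have norm less than one. The map $w\mapsto c-q(w^+,w^-)$ is a contraction of the ball $\|w\|\le\|c\|$. Its fixed point satisfies $\phi(c)=\phi(w^+)\phi(w^-)$. Thus $G(B_1)G(B_2)$ contains a neighborhood of the identity in $G(F_0)$.

Next, $G(F)$ is dense in $G(F_0)$. This is clear for $\GL_N$. For $E_8$, every element of $G(F_0)$ is a product of elements of root subgroups, because $F_0$ is a finite product of fields. We approximate the parameter of each factor by an element of $F$.

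It follows that $G(F_0)=G(B_1)G(B_2)G(F)$, which is contained in $G(F_1)G(F_2)$.
\end{proof}

\subsection{Gluing rational points}

\begin{proposition}\label{glue}
Let $G$ be $\GL_N$ or $E_8$. Let $Y$ be a smooth affine $F$-variety with a right $G$-action such that $G(L)$ has at most one orbit on $Y(L)$, for every field $L\supset F$. Assume that $Y(L)\ne\emptyset$ whenever $L\supset F$ is
\begin{enumerate}
\item[(i)] the fraction field of a one-dimensional $K$-affinoid domain, or
\item[(ii)] a complete discretely valued field whose residue field is $C_1$.
\end{enumerate}
Then $Y(F)\ne\emptyset$.
\end{proposition}
\begin{proof}
As $\rho$ tends to one, the rings $R_2$ increase, and their union is the bounded Robba ring $\mathcal{E}^\dagger$. This is a henselian discretely valued field with residue field $k((y))$ \cite[\S15.1]{Ked}. Let $\mathcal{E}$ be its completion. The field $k((y))$ is $C_1$, so $F\otimes_Q\mathcal{E}$ is a product of fields as in (ii). Hence the Weil restriction of $Y$ to $Q$ has an $\mathcal{E}$-point. This variety is smooth, and $\mathcal{E}^\dagger$ is henselian and dense in $\mathcal{E}$, so it also has an $\mathcal{E}^\dagger$-point. The finitely many coordinates of such a point lie in $R_2$ once $\rho$ is close enough to one. Fix such a $\rho$. We obtain a point $e_2\in Y(F_2)$.

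Choose $r$ with $\rho^r<|\pi|$, and put $u=y^r/\pi$. Then
$$R\subset K\langle u\rangle[y]\subset R_1.$$
The fraction field $Q'$ of the middle ring is finite over $\Frac K\langle u\rangle$. Hence $F\otimes_QQ'$ is a product of fields as in (i). It is contained in $F_1$, so we obtain a point $e_1\in Y(F_1)$.

Since $F_0$ is a product of fields, $e_2=e_1g$ for some $g\in G(F_0)$. By Lemma \ref{factor}, $g=g_1g_2$ with $g_i\in G(F_i)$. The point $e_1g_1=e_2g_2^{-1}$ has its coordinates in both $F_1$ and $F_2$. By \eqref{meet} it lies in $Y(F)$.
\end{proof}

\subsection{End of the proof}
Every finite extension of $F$ is again the fraction field of a complete normal local domain finite over $R$. So the following arguments apply to these extensions as well.

Let $Y$ be an $E_8$-torsor over $F$. It satisfies the hypotheses of Proposition \ref{glue}, by Theorem \ref{curves}(b) and Proposition \ref{dvf}. Hence $H^1(F,E_8)=1$.

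Next let $D$ be a central simple $F$-algebra of degree $d$, whose period $m$ is a power of $2$ or of $3$. Put $N=md$, and let $Y$ be the affine scheme of unital algebra homomorphisms from $D$ to the algebra of $N\times N$ matrices. It is a homogeneous space under $\GL_N$, acting by conjugation. By the Skolem--Noether theorem, $\GL_N(L)$ has at most one orbit on $Y(L)$. A simple $D_L$-module has dimension $d\cdot\operatorname{ind}(D_L)$. So $Y(L)\ne\emptyset$ if and only if $\operatorname{ind}(D_L)$ divides $m$. Lemma \ref{index} and Proposition \ref{glue} now show that $D$ has index $m$.

Finally, the fraction field of a two-dimensional complete local domain with algebraically closed residue field has cohomological dimension at most two. This includes the residue characteristic, where it is due to Kato (see \cite[Theorem 5.1]{Sai} and \cite{GO}). Thus $F$ satisfies the hypotheses of (A), and $E_8$-torsors over its finite extensions are trivial. This proves Theorem \ref{local}. \qed

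\section{Applications}\label{app}

\begin{proposition}
Let $F$ be one of the fields in Theorems \ref{surf}, \ref{curves} and \ref{local}. Let $G$ be a semisimple $F$-group and $\mu$ the kernel of its simply connected cover. Then the connecting map $H^1(F,G)\to H^2(F,\mu)$ is injective. In particular, every $F$-group of type $E_8$ is split.
\end{proposition}
\begin{proof}
After twisting by a cocycle $z$, the fiber through its class is the image of $H^1(F,{}_z\widetilde{G})$, where $\widetilde{G}$ is the simply connected cover. This set is a point by (S). For the last statement take $G=E_8$.
\end{proof}

\begin{proposition}
Let $A$ be as in Theorem \ref{surf} or Theorem \ref{curves}(b), and assume that $A$ is regular. Every torsor under a semisimple simply connected group scheme over $A$ is Zariski locally trivial.
\end{proposition}
\begin{proof}
Such a torsor is generically trivial by those theorems. A generically trivial torsor under a reductive group scheme over a regular local ring containing an infinite field is trivial \cite{FP}.
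\end{proof}

\end{document}
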